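\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Sz}{\mathbf{S}}
\newcommand{\Fl}{\mathbf{F}}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[A compactness result for chains of finite size]{A compactness result for chains of finite size and applications to Plateau's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
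\keywords{Plateau's problem, size minimization, flat chains, Caccioppoli partitions, algebraically compact groups}
\subjclass[2020]{49Q15, 49Q20, 49J45, 20K25}

\begin{abstract}
We prove a compactness result for rectifiable chains of bounded size which requires no bound on the multiplicities. We use it to determine the coefficient groups $G$ for which Plateau's problem for size is solvable. For $2\le m\le n-1$, the boundary of every rectifiable $m$-chain in $\R^n$ bounds a chain of least size if and only if $m=n-1$ or $G$ is algebraically compact. In particular, minimizers with real or rational multiplicities exist in every codimension, and the infimum of the size among integral currents with a given boundary is attained by a chain with profinite integer multiplicities.
\end{abstract}

\maketitle

\section{Introduction}

In the approach to Plateau's problem by {\sc Federer and Fleming} \cite{FF}, an $m$-dimensional surface $T$ in $\R^n$ consists of an oriented rectifiable set $E_T$ and a multiplicity $\theta_T\neq0$, and one minimizes the mass $\int_{E_T}|\theta_T|\,d\cH^m$. Mass minimizers do not display the triple junctions of soap films, since two sheets gain nothing by merging. This leads to the \emph{size}, introduced by {\sc Almgren} \cite{Almgren}, and to the problem
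\begin{align}\label{eq: plateau}
\min\{\Sz(T):\ \partial T=\partial T_0\},\qquad \Sz(T):=\cH^m(E_T),
\end{align}
where $T_0$ is given. The multiplicity no longer enters the energy. It only serves to express the boundary condition.

The difficulty is that a bound on the size gives no control on the multiplicities, so that a minimizing sequence need not have a limit. This obstruction is singled out in the survey of {\sc David} \cite{David}, where existence in \eqref{eq: plateau} is discussed as an open problem. For integral currents, {\sc Morgan} \cite{Morgan} proved existence when $m=n-1$ and the boundary is a smooth submanifold of the boundary of a convex body.

It is natural to admit multiplicities which are not integrable. In this way {\sc De Pauw and Hardt} \cite{DPH1} minimized $\int|\theta_T|^q\,d\cH^m$ for every $q\in(0,1]$, within a class of rectifiable scans. For $q=0$, that is, for the size, they obtained a stationary varifold and a minimal set as the limit of a minimizing sequence. These objects no longer carry the multiplicity which expresses the boundary condition. A general framework for such questions is the theory of flat chains over a normed abelian group $G$, due to {\sc Fleming} \cite{Fleming} and {\sc White} \cite{White1,White2}, see also \cite{DPH2}. The size is the mass associated with the norm $|g|=1$, $g\neq0$. The compactness theorem of this theory, however, requires the closed balls of $G$ to be compact. For the size, this means that $G$ is finite.

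Much more is known for formulations in which the unknown is a closed set. We mention the existence results of {\sc De Pauw} \cite{DP} and {\sc Fang} \cite{Fang} for spanning conditions in \v{C}ech homology, the latter for arbitrary coefficient groups, and the result of {\sc David and Labourie} \cite{DL} on sliding minimizers. They do not provide a chain with prescribed boundary.

A similar lack of a priori bounds occurs in fracture mechanics, where a deformation may diverge on pieces that are cut off by the crack. There it was overcome by {\sc Friedrich} \cite{Friedrich}. He sorts the pieces into groups whose values are well separated, and subtracts one translation on each group. This changes only very large jumps, which have the maximal cost anyway. In the same spirit, {\sc Bellettini, Marziani, and Scala} \cite{BMS} found liftings of circle-valued maps with least jump set, a problem closely related to \eqref{eq: plateau} for $G=\Z$ and $m=n-1$. They also showed that jump heights which are not integrable have to be admitted.

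The purpose of this paper is to carry the idea of \cite{Friedrich} over to arbitrary codimension, and to decide for which groups problem \eqref{eq: plateau} is solvable. Let $\cR_m(G)$ denote the compactly supported rectifiable $m$-chains in $\R^n$ of finite size with multiplicities in $G$. Recall that $G$ is \emph{algebraically compact} if a system of linear equations with integer coefficients has a solution in $G$ whenever all its finite subsystems do. For $2\le m\le n-1$ we show that the following are equivalent, see Theorems \ref{th: existence} and \ref{th: nonexistence}:
\begin{align*}
(i)&\ \ \text{for every $T_0\in\cR_m(G)$, problem \eqref{eq: plateau} has a solution in $\cR_m(G)$,}\\
(ii)&\ \ \text{$m=n-1$, or $G$ is algebraically compact.}
\end{align*}
Condition (ii) holds for $\R$, for $\Q$, and for the additive group of any field. Thus size minimizers with real multiplicities exist in every codimension, with no regularity or convexity assumption on the boundary. To our knowledge, (i) was not known for any infinite group when $2\le m\le n-2$.

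The group $\Z$ is not algebraically compact, so (i) fails for integer multiplicities as soon as the codimension is at least two. Nevertheless, the infimum of the size among integral currents with a given boundary is always attained by a chain over the profinite completion $\widehat\Z$, see Corollary \ref{cor: integral}. Two limitations should be kept in mind. Our minimizers have finite size, but we do not claim that their multiplicities are integrable, and so we do not solve \eqref{eq: plateau} within currents of finite mass. Moreover, the boundaries in our counterexamples are not required to have finite size.

In codimension one, two competitors differ by the boundary of a piecewise constant function, whose values can be translated as in \cite{Friedrich}. In higher codimension there is no such function. We retain the underlying principle: the energy only sees which linear relations hold among the diverging multiplicities, and not how large they are. We record these relations in an ultrapower of $G$, construct a limiting chain over the ultrapower, and then replace its multiplicities by elements of $G$ which obey the same relations. The use of an ultrapower followed by a retraction parallels the treatment of noncompact ambient spaces by {\sc Wenger} \cite{Wenger}.

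For the converse, we encode an unsolvable linear system in an infinite simplicial complex. We then cover the complex by a rapidly varying multiplicity, which forces every efficient competitor to follow it. A topological counterpart of the equivalence is the fact that \v{C}ech homology is exact precisely for algebraically compact coefficients, see \cite{Garavaglia}.

Section \ref{sec: preli} collects the tools on chains and groups. The compactness result is formulated and proved in Section \ref{sec: compactness}. Section \ref{sec: appli} contains the existence results and the counterexample.

\section{Notation and preliminaries}\label{sec: preli}

\textbf{Basic notation:} Throughout, $2\le m\le n-1$ and $\gamma:=m/(m-1)$. We write $B_r(x)$ for open balls, $\cH^l$ for Hausdorff measures, $|A|$ for the Lebesgue measure of a subset of a Euclidean space, and $P(A,D)$ for the perimeter of $A$ in an open set $D$. Every abelian group $G$ is given the complete norm $|g|=1$ for $g\ne0$.

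\textbf{Chains of finite size:} A polyhedral $l$-chain $P=\sum_ig_i[\sigma_i]$, with nonoverlapping oriented simplices $\sigma_i$ and $g_i\in G\setminus\{0\}$, has size and flat norm
$$\Sz(P)=\sum\nolimits_i\cH^l(\sigma_i),\qquad \Fl(P)=\inf\{\Sz(P-\partial R)+\Sz(R):\ R\text{ polyhedral}\}.$$
Flat chains are the elements of the completion with respect to $\Fl$. The size of a flat chain $T$ is the least value of $\liminf_i\Sz(P_i)$ over all polyhedral sequences $P_i\to T$. It is lower semicontinuous, and $\Fl(\partial T)\le\Fl(T)\le\Sz(T)$. By $\cR_l(G)$ we denote the flat $l$-chains with compact support and finite size. We use the following facts from \cite{Fleming,White1,White2,DPH2}.

\begin{itemize}
\item[(C1)] (Rectifiability.) Each $T\in\cR_l(G)$ is given by a bounded, oriented, countably $l$-rectifiable set $E_T$ of finite measure and a measurable multiplicity $E_T\to G\setminus\{0\}$ with countably many values. All such data define a chain. This is the theorem of \cite{White2}, which applies since $G$ is discrete. With $\mu_T:=\cH^l\res E_T$ we have $\Sz(T)=\mu_T(\R^n)$. Sums, and restrictions $T\res A$ to Borel sets, are computed pointwise on the multiplicities.

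\item[(C2)] (Maps.) The push-forward under a Lipschitz map commutes with $\partial$. Its multiplicity at almost every point is the signed sum of the multiplicities at the preimages. In particular, $1$-Lipschitz maps do not increase the size. A cycle $Z\in\cR_l(G)$, $l\ge1$, supported in $\overline{B_r(x)}$ bounds its cone, which has size at most $r\Sz(Z)$. A homomorphism $h:G\to G'$ acts on the multiplicities and induces a map $h_*$ which commutes with $\partial$. In the same way, an integral current defines a chain over any group containing $\Z$, compatibly with size and boundary.

\item[(C3)] (Slicing.) Let $T$ and $\partial T$ have finite size, and let $f:\R^n\to\R$ be Lipschitz. For a.e.\ $t$ the slice
$$\langle T,f,t\rangle:=\partial(T\res\{f<t\})-(\partial T)\res\{f<t\}$$
has finite size, and for all open sets $A$ and all $t_1<t_2$
$$\int_{t_1}^{t_2}\mu_{\langle T,f,t\rangle}(A)\,dt\le{\rm Lip}(f)\,\mu_T(A\cap\{t_1<f<t_2\}).$$
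\end{itemize}

A chain is \emph{cellular of level $j$} if it is a finite combination of faces of the cubical grid with vertices $2^{-j}\Z^n$. It is then also cellular of level $j+1$. We need the deformation theorem \cite{Fleming,White1} only for cycles.

\begin{theorem}\label{th: deformation}
There is $c=c(n)$ such that, for each $j\in\N$, every cycle $Z\in\cR_m(G)$ can be written as $Z=P+\partial R$, where $P$ is a cellular cycle of level $j$, $R\in\cR_{m+1}(G)$, and
$$\Sz(P)\le c\,\Sz(Z),\qquad \Sz(R)\le c\,2^{-j}\Sz(Z).$$
The supports of $P$ and $R$ lie within distance $c\,2^{-j}$ of $\spt Z$.
\end{theorem}

The next lemma is a standard companion of this theorem. The operator $\Pi_y$ in its proof is the one used in \cite{White1}.

\begin{lemma}\label{lemma: filling}
Let $\Omega$ be a closed coordinate cube with vertices in $\Z^n$, and let $P$ be a polyhedral $l$-cycle in $\Omega$, $1\le l\le n-1$. Then $P=\partial R$ for a polyhedral chain $R$ in $\Omega$ with $\Sz(R)\le C_\Omega\Fl(P)$. If $P$ is cellular of level $j$, then $R$ can be chosen cellular of level $j$.
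\end{lemma}

\begin{proof}
Choose a polyhedral $R'$ with $\Sz(P-\partial R')+\Sz(R')\le2\Fl(P)$. The nearest point projection onto $\Omega$ is piecewise affine and $1$-Lipschitz, so we may suppose that $R'$ lies in $\Omega$. Adding the cone over $P-\partial R'$ gives $R$.

Now let $P$ be cellular, and put $\eps=2^{-j}$. For a face $\sigma$ of the grid, let $\sigma'$ be the dual face, that is, the orthogonal cube of complementary dimension with the same center and side. For generic $y\in(-\eps/2,\eps/2)^n$, let $\Pi_yR$ be the cellular chain whose coefficient on $\sigma$ is the intersection number of $R$ with $\sigma'+y$. The operator $\Pi_y$ commutes with $\partial$ and fixes cellular chains, whence $\partial\Pi_yR=P$. The coefficient on $\sigma$ vanishes unless $\sigma'+y$ meets $\spt R$. This requires $\sigma\subset\Omega$, and it happens for a fraction of the $y$ not exceeding $\eps^{-l-1}\mu_R(N_\sigma)$, where $N_\sigma$ is the $n$-cube of side $2\eps$ concentric with $\sigma$. The cubes $N_\sigma$ have bounded overlap. Hence the average of $\Sz(\Pi_yR)$ is at most $c(n)\Sz(R)$, and we replace $R$ by a suitable $\Pi_yR$.
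\end{proof}

\textbf{Caccioppoli partitions:} An $l$-chain of finite size in $\R^l$ is a function $z:\R^l\to G$ with countably many values. We set
$$\Per(z,D):=\sum\nolimits_{g\in G}P(\{z=g\},D).$$
If $\Sz(\partial z)<\infty$, there are polyhedral $z_i\to z$ with $\Sz(\partial z_i)\to\Sz(\partial z)$, see \cite{Fleming}. By lower semicontinuity of the perimeter, $\Per(z,\R^l)<\infty$, that is, the level sets form a Caccioppoli partition. Conversely, in this case the series $\partial z=\sum_gg\,\partial[\{z=g\}]$ converges in size. By \cite[Theorem 4.17]{AFP}, the chain $\partial z$ is then carried by the interfaces between two level sets, its multiplicity is the difference of the two values, and
\begin{align}\label{eq: per}
\Per(z,D)=2\mu_{\partial z}(D).
\end{align}
Let $D\subset\R^m$ be a bounded connected Lipschitz domain, and let $g_0$ be a value whose level set in $D$ has maximal measure. The relative isoperimetric inequality, applied to the other level sets, gives the piecewise Poincar\'e inequality
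\begin{align}\label{eq: poincare}
|\{z\neq g_0\}\cap D|^{1/\gamma}\le\sum\nolimits_{g\neq g_0}|\{z=g\}\cap D|^{1/\gamma}\le C_D\Per(z,D).
\end{align}

\textbf{Algebraically compact groups:} A \emph{linear system over $G$} is a family of equations $\sum_ja_{ij}x_j=g_i$ with $a_{ij}\in\Z$ and $g_i\in G$, each containing finitely many unknowns. It is \emph{finitely solvable} if every finite subfamily has a solution in $G$. A subgroup $G\subset G'$ is \emph{pure} if $G\cap kG'=kG$ for all $k\in\N$. In this case, by the Smith normal form, a finite linear system over $G$ which is solvable in $G'$ is solvable in $G$. For the following theorem see \cite[Section 38]{Fuchs} and \cite[Section V.1]{EM}.

\begin{theorem}\label{th: algebra}
For an abelian group $G$ the following are equivalent.
\begin{itemize}
\item[(i)] Every finitely solvable linear system over $G$ is solvable.
\item[(ii)] Every countable, finitely solvable linear system over $G$ is solvable.
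\item[(iii)] If $G$ is pure in $G'$, there is a homomorphism $h:G'\to G$ with $h|_G={\rm id}$.
\end{itemize}
\end{theorem}

Such groups are called \emph{algebraically compact}. They include divisible groups, groups of bounded exponent, and groups admitting a compact Hausdorff group topology. An example of the last kind is $\widehat\Z=\varprojlim\Z/k\Z$, which contains $\Z$ as a pure subgroup. The system $x_i-3x_{i+1}=1$, $i\in\N$, shows that $\Z$ is not algebraically compact: it is finitely solvable, but for a solution the odd number $2x_1+1$ would be divisible by all powers of $3$.

\section{Compactness result for chains of finite size}\label{sec: compactness}

\subsection{Formulation of the compactness result}

The following theorem is the basis of all our existence results.

\begin{theorem}[Compactness without bounds on the multiplicities]\label{th: comp}
Suppose that $m=n-1$ or that $G$ is algebraically compact. Let $T_0\in\cR_m(G)$, and let $(T_k)_k\subset\cR_m(G)$ be supported in a fixed ball, with $\partial T_k=\partial T_0$ and $\sup_k\Sz(T_k)<\infty$.

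Then there are a subsequence (not relabeled), a Radon measure $\mu$, and a chain $T\in\cR_m(G)$ such that
\begin{align*}
(i)&\ \ \partial T=\partial T_0,\\
(ii)&\ \ \mu_{T_k}\stackrel{*}{\rightharpoonup}\mu\quad\text{and}\quad\mu_T\le\mu.
\end{align*}
In particular, $\Sz(T)\le\lim_k\Sz(T_k)$.
\end{theorem}

In general $T$ is not a limit of the chains $T_k$. If $G=\R$ and $T_k=T_0+k[\Sigma]$ for an $m$-sphere $\Sigma$, then no subsequence converges, either with respect to $\Fl$ or in the sense of currents. As in \cite{Friedrich}, the diverging part has to be subtracted first.

To describe this part, we fix a nonprincipal ultrafilter $\cU$ on $\N$. A property holds \emph{for most $k$} if it holds on a set belonging to $\cU$, and $\lim_\cU$ denotes the limit along $\cU$. The ultrapower $G^*$ is the group of all sequences in $G$, two sequences being identified if they agree for most $k$. The class of $(g_k)_k$ is nonzero if and only if $g_k\ne0$ for most $k$. Constant sequences give inclusions $G\subset G^*$ and $\cR_m(G)\subset\cR_m(G^*)$. The main ingredient of the proof is the following lemma, which holds for every group.

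\begin{lemma}[Limit with multiplicities in the ultrapower]\label{lemma: key}
Let $G$ be any abelian group. Let $T_0$ and $(T_k)_k$ be as in Theorem \ref{th: comp}, and suppose that $\mu_{T_k}\stackrel{*}{\rightharpoonup}\mu$. Then there is $T^*\in\cR_m(G^*)$ with $\partial T^*=\partial T_0$ and $\mu_{T^*}\le\mu$.
\end{lemma}

We first deduce the theorem, and prove the lemma in Section \ref{sec: key}.

\subsection{Replacement of the multiplicities}

\begin{proof}[Proof of Theorem \ref{th: comp}]
We pass to a subsequence with $\mu_{T_k}\stackrel{*}{\rightharpoonup}\mu$ and take $T^*$ from Lemma \ref{lemma: key}. It suffices to find $T\in\cR_m(G)$ with $\partial T=\partial T_0$ and $\mu_T\le\mu_{T^*}$.

\emph{Case 1 ($m=n-1$).} The cycle $T^*-T_0$ bounds its cone, which is a function $u:\R^n\to G^*$ with bounded support. Its level sets form a Caccioppoli partition. Choose a representative in each coset of $G$ in $G^*$, the representative of $G$ being $0$. Let $\varphi(a)\in G$ be the difference between $a\in G^*$ and the representative of its coset. Then
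\begin{align}\label{eq: phi}
\varphi(a)-\varphi(b)=a-b\qquad\text{whenever }a-b\in G.
\end{align}
The function $\varphi\circ u$ is a piecewise translation of $u$ in the sense of \cite{Friedrich}. We set $T:=T_0+\partial(\varphi\circ u)\in\cR_m(G)$. Away from the interfaces of $u$, both $T$ and $T^*$ agree with $T_0$. Consider a point on the interface between two values $a$ and $b$ at which the multiplicity of $T^*$ vanishes. There $a-b$ equals, up to sign, the multiplicity of $T_0$, which belongs to $G$. By \eqref{eq: phi} the multiplicity of $T$ vanishes as well. Hence $\mu_T\le\mu_{T^*}$.

\emph{Case 2 ($G$ algebraically compact).} The subgroup $G$ is pure in $G^*$. Indeed, if $g\in G$ equals $l$ times the class of $(g_k)_k$, then $g=lg_k$ for some $k$. Let $h:G^*\to G$ be given by Theorem \ref{th: algebra}(iii), and set $T:=h_*T^*$. Then $\partial T=h_*\partial T_0=\partial T_0$, and $\mu_T\le\mu_{T^*}$ since $h(0)=0$.
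\end{proof}

\subsection{Limit in the ultrapower}\label{sec: key}

The deformation theorem reduces the construction of $T^*$ to finitely many coefficients at each scale. It loses a dimensional factor in the size, which we recover by projecting onto tangent planes.

\begin{proof}[Proof of Lemma \ref{lemma: key}]
In this proof, $C$ is independent of $j$ and $k$.

\emph{Step 1 (Construction of $T^*$).} Theorem \ref{th: deformation}, applied to the cycles $T_k-T_0$, gives
\begin{align}\label{eq: approx k}
T_k=T_0+P^j_k+\partial R^j_k,\qquad\Sz(P^j_k)\le C,\qquad\Sz(R^j_k)\le C2^{-j},
\end{align}
where $P^j_k$ is a cellular cycle of level $j$. All these chains lie in a fixed coordinate cube $\Omega$ with integer vertices. Since $\Fl(P^{j+1}_k-P^j_k)\le C2^{-j}$, Lemma \ref{lemma: filling} yields cellular chains $Q^j_k$ of level $j+1$ in $\Omega$ with
$$P^{j+1}_k-P^j_k=\partial Q^j_k,\qquad\Sz(Q^j_k)\le C2^{-j}.$$
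For fixed $j$, only finitely many faces of the grid are involved. On each of them, the coefficients of $(P^j_k)_k$ define an element of $G^*$. This gives a cellular chain $P^j$ over $G^*$, and we define $Q^j$ likewise. Linear identities between coefficients pass to the classes. Moreover, a face has a nonzero coefficient in the limit exactly if it has one for most $k$. Therefore
$$\partial P^j=0,\qquad P^{j+1}-P^j=\partial Q^j,\qquad\Sz(P^j)\le C,\qquad\Sz(Q^j)\le C2^{-j}.$$
It follows that $P^j$ converges in the flat norm to a cycle $Z$ supported in $\Omega$, and $\Sz(Z)\le C$. We set $T^*:=T_0+Z\in\cR_m(G^*)$. Then $\partial T^*=\partial T_0$, and with $R^j:=\sum_{i\ge j}Q^i$ we have
\begin{align}\label{eq: approx limit}
T^*=T_0+P^j+\partial R^j,\qquad\Sz(R^j)\le C2^{-j}.
\end{align}

\emph{Step 2 (Projections).} Fix an oriented affine $m$-plane $V$. Let $\pi$ be the orthogonal projection onto $V$, and let $f=\dist(\cdot,V)$. For an $m$-chain $A$ of finite size and $(y,t)\in V\times(0,\infty)$, let $\Theta_A(y,t)$ be the multiplicity of $\pi_\#(A\res\{f<t\})$ at $y$. By (C2), for a.e.\ $y$ it is the signed sum of the multiplicities of $A$ at the finitely many points of $E_A\cap\pi^{-1}(y)\cap\{f<t\}$. Thus $\Theta_A$ is measurable, has countably many values, and is additive in $A$.

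Suppose that $A=\partial R$, where $R$ has finite size. The $(m+1)$-chain $\pi_\#(R\res\{f<t\})$ vanishes, and so $\pi_\#(A\res\{f<t\})=-\pi_\#\langle R,f,t\rangle$. By (C3) we get
\begin{align}\label{eq: theta}
|\{\Theta_{\partial R}\ne0\}|\le\Sz(R).
\end{align}
We claim that for every bounded measurable set $W\subset V\times(0,\infty)$
\begin{align}\label{eq: lsc}
|\{\Theta_{T^*}\neq0\}\cap W|\le\lim\nolimits_\cU|\{\Theta_{T_k}\neq0\}\cap W|.
\end{align}
Fix $j$ and write $P^j_k=\sum_\sigma g_{k,\sigma}[\sigma]$, summing over the $m$-faces of level $j$ in $\Omega$. Then
$$\Theta_{T_0+P^j_k}=\Theta_{T_0}+\sum\nolimits_\sigma n_\sigma\,g_{k,\sigma},$$
where the functions $n_\sigma$ take values in $\{0,\pm1\}$ and do not depend on $k$. The same formula holds for $P^j$ and its coefficients. Split $W$ into countably many measurable sets $W_i$ on which $\Theta_{T_0}$ and all $n_\sigma$ are constant. On $W_i$ the function $\Theta_{T_0+P^j_k}$ has a constant value $c_{i,k}$, and $\Theta_{T_0+P^j}$ equals the class of $(c_{i,k})_k$. Given finitely many $i$ for which this class is nonzero, for most $k$ we have $c_{i,k}\ne0$ for all of them. Consequently,
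$$|\{\Theta_{T_0+P^j}\neq0\}\cap W|\le\lim\nolimits_\cU|\{\Theta_{T_0+P^j_k}\neq0\}\cap W|.$$
By \eqref{eq: approx k}--\eqref{eq: theta}, this gives \eqref{eq: lsc} up to an error $C2^{-j}$. We let $j\to\infty$.

\emph{Step 3 (Blow-up).} By (C1) the set $E:=E_{T^*}$ is rectifiable. Hence, for $\cH^m$-a.e.\ $x\in E$ there is an $m$-dimensional $C^1$ submanifold $M\ni x$ with
$$\cH^m\big((E\triangle M)\cap B_{2r}(x)\big)=o(r^m)\qquad\text{as }r\to0.$$
Let $V$ be the affine tangent plane of $M$ at $x$. We fix $\eps\in(0,1)$ and use \eqref{eq: lsc} with
$$D_r:=V\cap B_r(x),\qquad W:=D_r\times(\eps r/2,\eps r).$$
The cylinder $K_r:=\pi^{-1}(D_r)\cap\{f<\eps r\}$ lies in $B_{(1+\eps)r}(x)$. For small $r$, the set $M\cap K_r$ is a graph over $D_r$ contained in $\{f<\eps r/2\}$. Therefore, for all $y\in D_r$ outside a set of measure $o(r^m)$ and all $t\in(\eps r/2,\eps r)$, the sum defining $\Theta_{T^*}(y,t)$ has exactly one term, and this term is nonzero. On the other hand, $\Theta_{T_k}(y,t)\ne0$ implies $y\in\pi(E_{T_k}\cap K_r)$ for a.e.\ $(y,t)\in W$. Dividing \eqref{eq: lsc} by $\eps r/2$, we find
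$$|D_r|-o(r^m)\le\lim\nolimits_\cU\mu_{T_k}(K_r)\le\mu\big(\overline{B_{(1+\eps)r}(x)}\big).$$
As $\eps$ is arbitrary, the upper $m$-dimensional density of $\mu$ is at least $1$ at $\cH^m$-a.e.\ point of $E$. By \cite[Theorem 2.56]{AFP} this implies $\mu\ge\cH^m\res E=\mu_{T^*}$.
\end{proof}

\section{Existence and nonexistence results for Plateau's problem}\label{sec: appli}

We first apply Theorem \ref{th: comp} to problem \eqref{eq: plateau}. We then show that its assumption on $G$ is necessary.

\subsection{Existence}

\begin{theorem}[Existence of size minimizers]\label{th: existence}
Suppose that $m=n-1$ or that $G$ is algebraically compact. Then for every $T_0\in\cR_m(G)$ the size attains its minimum on $\{T\in\cR_m(G):\ \partial T=\partial T_0\}$.
\end{theorem}

\begin{proof}
The nearest point projection onto a closed ball containing $\spt T_0$ preserves the boundary condition and does not increase the size. Hence there is a minimizing sequence supported in this ball. The chain given by Theorem \ref{th: comp} is a minimizer.
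\end{proof}

For $G=\widehat\Z$ the theorem identifies the limits of minimizing sequences of integral currents.

\begin{corollary}[Integral currents]\label{cor: integral}
Let $B$ be an $(m-1)$-dimensional integral current with compact support and $\partial B=0$. Then
$$\inf\{\Sz(T):\ T\text{ integral current with compact support},\ \partial T=B\}$$
equals $\min\{\Sz(T):\ T\in\cR_m(\widehat\Z),\ \partial T=B\}$. Every minimizing sequence $(T_k)_k$ of integral currents supported in a fixed ball has a subsequence with $\mu_{T_k}\stackrel{*}{\rightharpoonup}\mu_T$, where $T\in\cR_m(\widehat\Z)$ is a minimizer.
\end{corollary}

\begin{proof}
The minimum exists by Theorem \ref{th: existence}, and it does not exceed the infimum by (C2). Let $T$ be a minimizer and $\eps>0$. By the classical deformation theorem \cite{FF}, $B=B'+\partial A$ with an integral polyhedral cycle $B'$ and an integral current $A$ of mass, hence of size, less than $\eps$. Choose polyhedral chains $P_i\to T-A$ over $\widehat\Z$ with $\Sz(P_i)\to\Sz(T-A)$. After a projection, we may assume that they lie in a fixed cube. The polyhedral cycles $B'-\partial P_i$ tend to zero in the flat norm. Filling them by Lemma \ref{lemma: filling}, we obtain a polyhedral chain $P$ over $\widehat\Z$ with
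$$\partial P=B',\qquad\Sz(P)\le\Sz(T)+2\eps.$$
Triangulate $\spt P$ so that $P$ and $B'$ are simplicial. The identity $\partial P=B'$ is then a finite linear system over $\Z$ for the coefficients of $P$. As $\Z$ is pure in $\widehat\Z$, it has an integer solution $P'$ on the same simplices. The integral current $P'+A$ has boundary $B$ and size at most $\Sz(T)+3\eps$. This proves the first assertion.

For the second, we apply Theorem \ref{th: comp} to $(T_k)_k$ with $G=\widehat\Z$. We get a competitor $T$ with $\mu_T\le\mu$, where $\mu(\R^n)$ is the minimal value. Hence $T$ is a minimizer and $\mu_T=\mu$.
\end{proof}

\subsection{Nonexistence}

\begin{theorem}[Necessity of algebraic compactness]\label{th: nonexistence}
Let $2\le m\le n-2$, and suppose that $G$ is not algebraically compact. Then there is $T_0\in\cR_m(G)$ such that the size has no minimum on $\{T\in\cR_m(G):\ \partial T=\partial T_0\}$.
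\end{theorem}

We keep these assumptions for the rest of the paper. The proof rests on two lemmas, which are proved in Section \ref{sec: lemmas}. The first turns a linear system into a filling problem. For an oriented $m$-simplex $F$ and an oriented $(m-1)$-simplex $e$, we denote by $[F:e]\in\{0,\pm1\}$ the coefficient of $e$ in $\partial[F]$.

\begin{lemma}[Geometric realization of a linear system]\label{lemma: complex}
There are a countable family $\cF$ of closed oriented $m$-simplices in $\R^n\setminus\{0\}$, with family $\cE$ of $(m-1)$-faces (each with a fixed orientation), and elements $(b_e)_{e\in\cE}$ of $G$ with the following properties.
\begin{itemize}
\item[(i)] Every neighborhood of $0$ contains all but finitely many $F\in\cF$. The sums $a:=\sum_F\cH^m(F)$ and $L:=\sum_e\cH^{m-1}(e)$ are finite.
\item[(ii)] The intersection of two distinct simplices of $\cF$ is a common $(m-1)$-face or has dimension at most $m-2$.
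\item[(iii)] The system
\begin{align}\label{eq: system}
\sum\nolimits_{F\in\cF}[F:e]\,x_F=b_e,\qquad e\in\cE,
\end{align}
is finitely solvable, but not solvable.
\item[(iv)] For each $F\in\cF$ there are a finite set $\cE_F\subset\cE$ and an infinite set $G_F\subset G$ such that the equations with $e\in\cE_F$ have no solution with $x_F\in G_F$.
\end{itemize}
\end{lemma}

We fix these data and set $B_0:=\sum_eb_e[e]\in\cR_{m-1}(G)$. Let $\pi_F$ be the orthogonal projection onto the plane of $F$, and define
$$X_F:=\{0\}\cup\partial F\cup\bigcup\nolimits_{F'\neq F}F',\qquad F^\circ:=F\setminus X_F,\qquad d_F:=\tfrac14\dist(\cdot,X_F).$$
The set $X_F$ is closed and contains $\spt B_0$. By (i) and (ii), $F^\circ$ arises from the relative interior of $F$ by removing finitely many closed convex sets of dimension at most $m-2$. Hence it is relatively open, connected, and of full measure in $F$. For $0<t\le1$ let
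$$U_F(t):=\{x:\ \pi_F(x)\in F^\circ,\ |x-\pi_F(x)|<t\,d_F(\pi_F(x))\},\qquad U(t):=\bigcup\nolimits_FU_F(t).$$
Clearly $U_F(1)\cap X_F=\emptyset$. The sets $U_F(1)$ are pairwise disjoint. Indeed, the projections $y\in F^\circ$ and $y'\in(F')^\circ$ of a common point would satisfy $|y-y'|<d_F(y)+d_{F'}(y')\le\frac12|y-y'|$.

Given $Z\in\cR_m(G)$ with $\partial Z=B_0$, we denote by $z^t_F:F^\circ\to G$ the multiplicity of $(\pi_F)_\#(Z\res U_F(t))$, and we set
\begin{align}\label{eq: s}
s(t):=\mu_Z(\R^n\setminus U(t)),\qquad\lambda(t):=s(t)+|s'(t)|.
\end{align}
Since $s$ is nonincreasing, $\lambda$ is defined almost everywhere. It measures how much $Z$ strays from the complex.

\begin{lemma}[Estimates for the projected multiplicities]\label{lemma: estimates}
For each $F\in\cF$ and each closed $m$-cube $Q\subset F^\circ$ there is a constant $C_Q$ such that, for all $Z\in\cR_m(G)$ with $\partial Z=B_0$ and a.e.\ $t\in(0,1)$,
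\begin{align*}
(i)&\ \ \Per(z^t_F,{\rm int}\,Q)\le C_Q\lambda(t),\\
(ii)&\ \ |\{y\in Q:\ z^t_F(y)\in G_F\}|\le C_Q\lambda(t)^\gamma.
\end{align*}
Moreover, $s(t)>0$ for all $t\in(0,1)$.
\end{lemma}

We now subtract from the fillings of $B_0$ a chain whose multiplicity on $F$ takes many different values in $G_F$. A competitor then pays for the whole complex, except where it cancels this multiplicity. Lemma \ref{lemma: estimates} will show that it always saves less in this way than it spends away from the complex.

\begin{proof}[Proof of Theorem \ref{th: nonexistence}]
\emph{Step 1 (Choice of the multiplicity).} Fix $\beta\in(1,\gamma)$, and then $\eta\in(0,\frac12)$ so small that
\begin{align}\label{eq: eta}
\tfrac12\big(1-\tfrac1\beta\big)\eta^{-1/\beta}>a^{1-1/\beta}.
\end{align}
Write each $F^\circ$ as a countable union of closed $m$-cubes with disjoint interiors, and enumerate all these cubes as $(Q_i)_{i\ge1}$. Divide $Q_i\subset F^\circ$ into $N_i^m$ congruent subcubes, with $N_i$ to be chosen. Define $w$ on $Q_i$ by assigning pairwise distinct elements of $G_F$ to the subcubes. For $Z$ as in Lemma \ref{lemma: estimates} we put
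$$H_i(t):=|\{y\in Q_i:\ z^t_F(y)=w(y)\}|.$$
Let $v=|Q_i|N_i^{-m}$. On a level set $A$ of $z^t_F$ in $Q_i$, the equality $z^t_F=w$ can hold in at most one subcube. So $A$ contributes to $H_i(t)$ at most $\min\{v,|A|\}\le v^{1/m}|A|^{1/\gamma}$. We estimate the contribution of a largest level set by $v$, and sum over the others by \eqref{eq: poincare} and Lemma \ref{lemma: estimates}(i). Together with Lemma \ref{lemma: estimates}(ii), this gives for a.e.\ $t$
$$H_i(t)\le C_i\min\big\{N_i^{-1}(1+\lambda(t)),\ \lambda(t)^\gamma\big\},$$
where $C_i$ depends on neither $Z$ nor $N_i$. Since $\gamma>\beta$, there is $\lambda_i\in(0,1)$ with $C_i\lambda^\gamma\le2^{-i}\eta\lambda^\beta$ for $\lambda\le\lambda_i$. For $\lambda\ge\lambda_i$, the quotient $(1+\lambda)/\min\{\lambda,\lambda^\beta\}$ is bounded. We can therefore fix $N_i$ so large that $H_i(t)\le2^{-i}\eta\min\{\lambda(t),\lambda(t)^\beta\}$. Thus, for every $Z$ with $\partial Z=B_0$,
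\begin{align}\label{eq: holes}
\sum\nolimits_iH_i(t)\le\eta\min\{\lambda(t),\lambda(t)^\beta\}\qquad\text{for a.e. }t\in(0,1).
\end{align}
Let $W\in\cR_m(G)$ be the chain with multiplicity $w$ on the oriented simplices of $\cF$. Our boundary datum is $B:=B_0-\partial W$.

\emph{Step 2 (Upper bound).} Let $r>0$. Only finitely many $e\in\cE$ are not contained in $B_r(0)$. Solving the corresponding equations of \eqref{eq: system}, we obtain a finite sum $P_r=\sum_Fx_F[F]$ such that $B_0-\partial P_r$ is carried by the faces $e\subset B_r(0)$. Its size is at most $L$ and tends to zero as $r\to0$. In particular $\partial B_0=0$. Let $K_r$ be the cone over the cycle $B_0-\partial P_r$. Then
$$\partial(P_r+K_r-W)=B,\qquad\Sz(P_r+K_r-W)\le a+rL.$$
Hence $B=\partial T_0$ for some $T_0\in\cR_m(G)$, and the infimum of the size is at most $a$.

\emph{Step 3 (Strict lower bound).} It remains to show that there is no $T\in\cR_m(G)$ with $\partial T=B$ and $\Sz(T)\le a$. Suppose that there is one. Then $Z:=T+W$ satisfies $\partial Z=B_0$. Since $W$ is carried by $U(t)$, we have $s(t)=\mu_T(\R^n\setminus U(t))\le a$. The chain $(\pi_F)_\#(T\res U_F(t))$ has multiplicity $z^t_F-w$, and so
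$$\mu_T(U_F(t))\ge\cH^m(F)-|\{z^t_F=w\}|.$$
Summing over the disjoint sets $U_F(t)$, we obtain
$$a\ge\Sz(T)\ge s(t)+a-\sum\nolimits_iH_i(t).$$
By \eqref{eq: holes}, it follows that $s\le\eta\min\{\lambda,\lambda^\beta\}$ almost everywhere. As $\eta<\frac12$, the first bound gives $s\le|s'|$, and thus $\lambda\le2|s'|$. The second bound then gives $|s'|\ge\frac12(s/\eta)^{1/\beta}$. By Lemma \ref{lemma: estimates}, $s$ is positive on $(0,1)$. Therefore the nonincreasing function $s^{1-1/\beta}$ satisfies
$$\big(s^{1-1/\beta}\big)'\le-\tfrac12\big(1-\tfrac1\beta\big)\eta^{-1/\beta}\qquad\text{a.e. in }(0,1).$$
Its values lie in $(0,a^{1-1/\beta}]$, which contradicts \eqref{eq: eta}.
\end{proof}

\subsection{Proofs of Lemma \ref{lemma: complex} and Lemma \ref{lemma: estimates}}\label{sec: lemmas}

In the first proof, the assumption $m\ge2$ enters in Step 1, and the assumption $m\le n-2$ in Step 3.

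\begin{proof}[Proof of Lemma \ref{lemma: complex}]
\emph{Step 1 (An abstract complex).} By Theorem \ref{th: algebra} there is a countable linear system over $G$ which is finitely solvable but not solvable. We write each term $kx$ as a sum of $|k|$ terms $\pm x$, give each occurrence of an unknown a new name, and add equations stating that consecutive copies of the same unknown agree. The resulting countable system
\begin{align}\label{eq: system0}
\sum\nolimits_ja_{ij}x_j=g_i
\end{align}
is again finitely solvable and not solvable. Its coefficients lie in $\{0,\pm1\}$, and each unknown occurs in at most three equations.

For each equation $i$, let $\Sigma_i$ be the boundary of an abstract oriented $m$-simplex, these spheres being disjoint. For each unknown $x_j$ we take a finely triangulated oriented $m$-sphere. From it we remove one open $m$-simplex for each equation in which $x_j$ occurs, in such a way that no two removed simplices share a vertex or are joined by an edge. We call the result $M_j$, and we identify its boundary components simplicially with the corresponding $\Sigma_i$ so that $\partial M_j=\sum_ia_{ij}\Sigma_i$. Both signs can be achieved, since a transposition of two vertices reverses the orientation. We obtain a countable, locally finite simplicial complex.

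Put $b_e=g_i$ on the $(m-1)$-simplices $e$ of $\Sigma_i$, oriented as $\Sigma_i$, and $b_e=0$ on all others. Since $m\ge2$, the manifold $M_j$ is connected. Hence the equations \eqref{eq: system} at its interior faces say that $x_F$ has a common value $x_j$ on all its $m$-simplices. The equations at the faces of $\Sigma_i$ then reduce to the $i$-th equation of \eqref{eq: system0}. Thus (iii) holds for the abstract complex.

\emph{Step 2 (Removal of superfluous simplices).} We go through the $m$-simplices $F$ in some enumeration, and append the equation $x_F=0$ whenever the system obtained so far remains finitely solvable. The final system is still finitely solvable and not solvable. Let $\cF$ consist of the simplices for which no equation was appended, and discard the others. Equations at faces which belong to no $F\in\cF$ now read $0=b_e$. They hold by finite solvability and can be dropped. So (iii) is preserved.

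Let $F\in\cF$. By construction, some finite set $\cE_F$ of equations has no solution with $x_F=0$. The values of $x_F$ in the solutions of these equations form a coset $A_F$ of a subgroup of $G$, and $0\notin A_F$. We set $G_F:=G\setminus A_F$. If $A_F$ is infinite, then $G_F$ contains the corresponding infinite subgroup. If $A_F$ is finite, then $G_F$ is infinite because $G$ is, finite groups being algebraically compact. This proves (iv).

\emph{Step 3 (General position).} Enumerate the vertices as $v_1,v_2,\ldots$, and let $\nu_l$ be the number of simplices in $\cF\cup\cE$ containing $v_l$. We place the vertices in $\R^n$ one after the other, so that $|v_l|\le2^{-l}/\nu_l$ and any $n+1$ or fewer of the points $0,v_1,v_2,\ldots$ are affinely independent. Each simplex is realized as the convex hull of its vertices. No simplex contains $0$, all diameters are at most $1$, and their sum is finite. This gives (i).

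If two distinct simplices of $\cF$ have at most $n+1$ vertices in total, their intersection is a common face, possibly empty. Otherwise their planes span $\R^n$, and the intersection has dimension at most $2m-n\le m-2$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma: estimates}]
All constants in this proof are independent of $Z$ and $t$.

\emph{Step 1 (Perimeter estimate).} Let $D\subset\subset F^\circ$ be relatively open and let $c:=\inf_Dd_F>0$. The function
$$f(x):=\min\Big\{1,\ \frac{|x-\pi_F(x)|}{\max\{d_F(\pi_F(x)),c\}}\Big\}$$
is Lipschitz on $\R^n$. Within $\pi_F^{-1}(D)$ we have $\{f<t\}=U_F(t)$ for $t<1$, and this set does not meet $\spt B_0$. Hence, in $D$, the chain $(\pi_F)_\#(Z\res\{f<t\})$ agrees with $z^t_F$, and its boundary agrees with $(\pi_F)_\#\langle Z,f,t\rangle$. By \eqref{eq: per} and (C3), for $0<t_1<t_2<1$,
$$\int_{t_1}^{t_2}\Per(z^t_F,D)\,dt\le2\,{\rm Lip}(f)\,\mu_Z\big(U_F(t_2)\setminus U_F(t_1)\big)\le C_D\big(s(t_1)-s(t_2)\big).$$
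Differentiating, we find
\begin{align}\label{eq: perD}
\Per(z^t_F,D)\le C_D|s'(t)|\qquad\text{for a.e. }t\in(0,1).
\end{align}
In particular, (i) holds.

\emph{Step 2 (Prevailing values).} Fix an $m$-dimensional ball $D_F\subset\subset F^\circ$. Let $x^t_F\in G$ be a value of $z^t_F$ whose level set in $D_F$ has maximal measure. We claim that for each compact set $K\subset F^\circ$
\begin{align}\label{eq: prevailing}
|\{z^t_F\neq x^t_F\}\cap K|\le C_K\lambda(t)^\gamma\qquad\text{for a.e. }t.
\end{align}
As $F^\circ$ is connected, there is a connected Lipschitz domain $D\subset\subset F^\circ$ containing $K\cup D_F$. By \eqref{eq: poincare} and \eqref{eq: perD}, $z^t_F$ is constant on $D$ outside a set of measure at most $C\lambda(t)^\gamma$. If this bound is less than $|D_F|/2$, the constant is $x^t_F$. Otherwise \eqref{eq: prevailing} holds trivially for large $C_K$.

\emph{Step 3 (The equations).} We show that for each $e\in\cE$ there is $\delta_e>0$ such that, for a.e.\ $t$,
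\begin{align}\label{eq: equations}
\lambda(t)<\delta_e\quad\Longrightarrow\quad\sum\nolimits_F[F:e]\,x^t_F=b_e.
\end{align}
By Lemma \ref{lemma: complex}(i),(ii), we can choose a point $p$ in the relative interior of $e$ which has positive distance from the union of the simplices of $\cF$ not having $e$ as a face. We use orthonormal coordinates $x=(x',x'')\in\R^{m-1}\times\R^{n-m+1}$ centered at $p$, with $e\subset\{x''=0\}$. Near $p$, each of the finitely many $F\supset e$ coincides with a half-plane $\{(y',\ell u_F):\ \ell\ge0\}$, where the $u_F$ are distinct unit vectors. Define the $1$-Lipschitz map
$$\Psi:\R^n\to\R^m,\qquad\Psi(x):=(x',\rho(x'')),\qquad\rho(x''):=\max\Big\{\tfrac12|x''|,\ \max_{F\supset e}x''\cdot u_F\Big\}.$$
Let $I=(-r,r)^m$ and let $I^+$ be its upper half. For small $r$, the set $\Psi^{-1}(I)$ is a small neighborhood of $p$.

For every $F\in\cF$ we have $p\in X_F$. Hence $x\in U_F(1)$ implies $|x-p|\ge\frac34|\pi_F(x)-p|$. For small $r$, it follows that $\Psi^{-1}(I)$ meets $U_F(1)$ only if $F\supset e$, and that the projections $\pi_F(x)$ of the points $x\in U_F(1)\cap\Psi^{-1}(I)$ are close to $p$.

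Now let $F\supset e$, and let $x\in U_F(1)$ be close to $p$. Write $\pi_F(x)=(y',\ell u_F)$ and $x''=\ell u_F+\zeta$, where $\zeta\cdot u_F=0$. The set $X_F$ contains $(y',0)$, and also $(y',\ell u_{F'})$ for each other $F'\supset e$. Therefore $|\zeta|<\ell/4$ and $|\zeta|<\frac\ell4|u_F-u_{F'}|$. It follows that $\frac12|x''|<\ell$ and
$$x''\cdot(u_F-u_{F'})\ge\tfrac\ell2|u_F-u_{F'}|^2-|\zeta||u_F-u_{F'}|>0.$$
Thus $\rho(x'')=\ell$. In other words, $\Psi=\Psi\circ\pi_F$ on $U_F(1)$ near $p$, and there $\Psi$ maps $F$ isometrically to the upper half-space.

We orient $\R^m$ so that the boundary of the upper half-space is oriented as $\Psi(e)$. The chain $\Psi_\#Z$ vanishes on the lower half-space, and in $I$ its boundary is $b_e\Psi_\#[e]$. By \eqref{eq: per} and \eqref{eq: poincare}, a chain without boundary in $I$ is constant there. Hence $\Psi_\#Z$ has multiplicity $b_e$ on $I^+$. On the other hand, the multiplicity of $\Psi_\#(Z\res U_F(t))$ on $I^+$ is $[F:e]\,z^t_F\circ(\Psi|_F)^{-1}$, and the image of $Z\res(\R^n\setminus U(t))$ has size at most $s(t)$. Consequently,
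$$\sum\nolimits_{F\supset e}[F:e]\,z^t_F\circ(\Psi|_F)^{-1}=b_e$$
on $I^+$, outside a set of measure at most $\lambda(t)$. Fix a closed cube $J\subset I^+$. Its preimages in the simplices $F\supset e$ are compact subsets of $F^\circ$. By \eqref{eq: prevailing}, if $\lambda(t)$ is small enough, there is a point of $J$ at which the last identity holds and each $z^t_F\circ(\Psi|_F)^{-1}$ equals $x^t_F$. This proves \eqref{eq: equations}.

\emph{Step 4 (Conclusion).} Let $\delta_F:=\min_{e\in\cE_F}\delta_e$. If $\lambda(t)<\delta_F$, then $x^t_F\notin G_F$ by \eqref{eq: equations} and Lemma \ref{lemma: complex}(iv), so (ii) follows from \eqref{eq: prevailing}. If $\lambda(t)\ge\delta_F$, then (ii) holds as soon as $C_Q\ge|Q|\delta_F^{-\gamma}$.

Finally, suppose that $s(t_0)=0$ for some $t_0<1$. Then $\lambda=0$ on $(t_0,1)$. Since $\cE$ is countable, \eqref{eq: equations} shows that $(x^t_F)_F$ solves the whole system \eqref{eq: system} for a.e.\ $t\in(t_0,1)$. This contradicts Lemma \ref{lemma: complex}(iii).
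\end{proof}

\end{document}
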